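\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{hypS}{Hypothesis S}
\newtheorem*{hypG}{Hypothesis G}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Zeros of linear combinations off the critical line]{The Bombieri--Hejhal conjecture on the zeros of linear combinations of $L$-functions off the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

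\begin{abstract}
Let $F$ be a real linear combination of $J\ge2$ $L$-functions with a common functional equation. Bombieri and Hejhal conjectured that the number of zeros of $F$ off the critical line up to height $T$ has order $T\log T/\sqrt{\log\log T}$. We prove the conjectured upper bound, assuming the generalized Riemann hypothesis and a bound for the frequency of small gaps between the zeros of each $L$-function. Assuming instead the GUE hypothesis, with an error that saves powers of $\log\log T$, we prove the whole conjecture in the form of an asymptotic formula with an explicit constant. For the Davenport--Heilbronn function, the proportion of zeros off the line is then asymptotic to $(1-\gamma_0)\sqrt{2/(\pi\log\log T)}$, where $\gamma_0$ is Euler's constant.
\end{abstract}

\maketitle

\section{Introduction}

A Dirichlet series may satisfy a functional equation of Riemann's type and still violate the Riemann hypothesis. The classical examples go back to Davenport and Heilbronn \cite{DH}. They include a combination of the two complex Dirichlet $L$-functions modulo $5$, and Epstein zeta functions of class number greater than one. These functions are linear combinations of Euler products, and the basic question about them is how many of their zeros leave the critical line.

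We work with essentially the class considered by Lamzouri and Lee \cite{LL}. Let $J\ge2$, and let $L_1,\dots,L_J$ be meromorphic functions of finite order, with no pole other than possibly $s=1$, which satisfy the following assumptions.
\begin{enumerate}
\item[A1:] (Euler product) For $\re(s)>1$, $L_j(s)=\prod_p\prod_{i\le d_0}(1-\alpha_{j,i}(p)p^{-s})^{-1}$, with $|\alpha_{j,i}(p)|\le p^{\theta_0}$ and $\theta_0<1/2$. We write $\log L_j(s)=\sum_n\beta_{L_j}(n)n^{-s}$.
\item[A2:] (Functional equation) There is a common factor $\mathcal G(s)=Q^s\prod_k\Gamma(\lambda_ks+\mu_k)$, with $Q,\lambda_k>0$ and $\re(\mu_k)\ge0$, such that $\Lambda_j=\mathcal GL_j$ satisfies $\Lambda_j(s)=\varkappa_j\overline{\Lambda_j(1-\bar s)}$, where $|\varkappa_j|=1$. The degree is $d=2\sum_k\lambda_k$.
\item[A3:] (Ramanujan hypothesis on average) $\sum_{p\le x}\sum_i|\alpha_{j,i}(p)|^2\ll_\eps x^{1+\eps}$.
\item[A4:] (Zero density hypothesis) For some $c_1,c_2>0$ and all $\sigma\ge1/2$, the function $L_j$ has $O(T^{1-c_1(\sigma-1/2)}(\log T)^{c_2})$ zeros with $\re(s)\ge\sigma$ and $T\le\im(s)\le2T$.
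\item[A5:] (Selberg orthogonality) With constants $\xi_j>0$ and $c_{j,k}$,
$$\sum_{p\le x}\frac{\beta_{L_j}(p)\overline{\beta_{L_k}(p)}}p=\one_{j=k}\,\xi_j\log\log x+c_{j,k}+O\Big(\frac1{\log x}\Big).$$
\end{enumerate}
All of these hold for distinct primitive Dirichlet $L$-functions of the same conductor and parity. We fix non-zero real numbers $b_j$ and put
$$F(s)=\sum_{j=1}^Jb_j\varkappa_j^{-1/2}L_j(s),\qquad V=\log\log T,\qquad \ell=\frac d{2\pi}\log T .$$
By the argument principle, $F$ has $N_F(T)=T\ell+O(T)$ zeros with $T\le\im(s)\le2T$, of which $O(\log T)$ have ordinate in any given unit interval. Let $N_F^{\rm off}(T)$ count those off the critical line, and let $N_F^*(T)$ count those that are off the line or multiple.

Montgomery conjectured that $N_F^{\rm off}(T)=o(T\log T)$. Bombieri and Hejhal \cite{BH} proved this under the generalized Riemann hypothesis (GRH), together with the hypothesis that small gaps between the zeros of each $L_j$ are rare. Unconditional results give a positive proportion of zeros on the line. See Selberg \cite{Se} and Dousselin \cite{Do} for degree one, and Rezvyakova \cite{Re} for degree two. Recently Lamzouri \cite{La} obtained $31\%$ for a combination of two Dirichlet $L$-functions.

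Bombieri and Hejhal went further, and conjectured that
\begin{equation}\label{BHconj}
N_F^{\rm off}(T)\asymp\frac{T\log T}{\sqrt{\log\log T}}.
\end{equation}
This led Hejhal \cite{He1,He2}, and then Lamzouri and Lee \cite{LL}, to count the zeros with $\re(s)\ge1/2+1/G$. The latter authors showed that there are $\sim K_0TG/\sqrt{\log G}$ of them when $V\le G\le(\log T)^\nu$, for a small $\nu>0$. Here
$$K_0=\sum_{j=1}^JK_j,\qquad K_j=\frac1{4\pi}\E\big(u_j\one_{u_j=\max_ku_k}\big),$$
where the $u_j$ are independent centered Gaussian variables of variance $\xi_j/2$. The zeros responsible for \eqref{BHconj} should, however, lie within $O(1/\log T)$ of the line, and these works do not reach them. As far as we know, no upper bound of the conjectured order has appeared, even conditionally. For the analogous problem about unitary matrices of size $N$, Barhoumi, Hughes, Najnudel and Nikeghbali \cite{BHNN} bounded the proportion of zeros off the unit circle by $O((\log N)^{-1/22})$.

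In this paper we prove \eqref{BHconj} under hypotheses on the zeros of the $L_j$. Let $\pr_T$ and $\E_T$ refer to a point $t$ chosen uniformly in $[T,2T]$. The \emph{normalized ordinates} of an $L$-function are the numbers $x_\gamma=\ell(\gamma-t)$, where $\gamma$ runs with multiplicity over the ordinates of its non-trivial zeros.

\begin{hypS}
There are $\alpha,C>0$ with the following property. Let $j\le J$ and $0<\eps<1$, and let $m_1,\dots,m_k\in[0,V^2]$ be distinct integers. Then the probability that every interval $[m_i-1,m_i+2]$ contains two normalized ordinates of $L_j$ at distance at most $\eps$ does not exceed $(C\eps^\alpha)^k+CV^{-2}$.
\end{hypS}

For $k=1$ this is a quantitative form of the spacing hypothesis of \cite{BH}. It asks only for an upper bound, for one $L$-function at a time. Both the sine process and the Poisson process satisfy it.

\begin{thm}\label{Upper}
Suppose that $L_1,\dots,L_J$ satisfy A1--A5, the GRH and Hypothesis S. Then
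$$N_F^{\rm off}(T)\le N_F^*(T)\ll\frac{T\log T}{\sqrt{\log\log T}}.$$
If Hypothesis S is assumed only for $k=1$, this holds with an extra factor $\log\log\log T$.
\end{thm}

For an asymptotic formula we need the local statistics of the zeros. Suppose that $L_j=\prod_{a\in I_j}M_a$, where $I_1,\dots,I_J$ is a partition of $\{1,\dots,q\}$. We assume that $M_1,\dots,M_q$ are $L$-functions satisfying A1 and A3--A5 with all $\xi$'s equal to $1$, and that each $M_a$ has its own functional equation of type A2, of integer degree $d_a\ge1$. Thus $\xi_j=|I_j|$. Put
$$\delta_a=d_a/d,\qquad h_j=-\sum_{a\in I_j}\delta_a\log\delta_a,\qquad \mathsf K_\delta(x,y)=\frac{\sin\pi\delta(x-y)}{\pi(x-y)}.$$

\begin{hypG}
For every $B>0$, uniformly for real functions $\phi_1,\dots,\phi_q$ supported in $[-V^B,V^B]$ with Lipschitz constant at most $V^B$,
$$\E_T\exp\Big(i\sum_{a=1}^q\ \sum_{\gamma\text{ of }M_a}\phi_a(x_\gamma)\Big)=\prod_{a=1}^q\det\big(I+(e^{i\phi_a}-1)\mathsf K_{\delta_a}\big)+O_B(V^{-B}).$$
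\end{hypG}

With fixed $\phi_a$ and error $o(1)$, this is the GUE hypothesis that the ordinates converge to independent sine processes. The arithmetic corrections are expected to be of size $(\log T)^{-c}$, which is far smaller than the error we allow.

\begin{thm}\label{Main}
Let the $L_j$ be as above, and assume Hypothesis G. Then
$$N_F^{\rm off}(T)=C_F\frac{T\log T}{\sqrt{\log\log T}}+O\bigg(\frac{T\log T(\log\log\log T)^2}{\log\log T}\bigg),\qquad C_F=4d\sum_{j=1}^J(1-\gamma_0+h_j)\frac{K_j}{\xi_j},$$
where $\gamma_0$ is Euler's constant and $C_F>0$. The same formula holds for $N_F^*(T)$.
\end{thm}

\begin{rem}
If every $L_j$ is one of the $M_a$, then $C_F=4d(1-\gamma_0)K_0$. For the Davenport--Heilbronn function, the proportion of zeros off the line is therefore $\sim(1-\gamma_0)\sqrt{2/(\pi V)}$. The Epstein zeta function of $x^2+5y^2$ equals $\zeta(s)L(s,\chi_{-20})+L(s,\chi_{-4})L(s,\chi_5)$, and for it the proportion is $\sim(1-\gamma_0+\log2)/\sqrt{\pi V}$.
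\end{rem}

\begin{rem}
Both theorems are conditional. Since $F$ imitates each $L_j$ on a positive proportion of the line, one cannot expect to prove even Montgomery's conjecture without knowing that almost all zeros of the $L_j$ are critical and simple. Theorem \ref{Main} does not assume the GRH. Neither theorem assumes any independence between the zeros and the size of the $L$-functions. This is the main difficulty, because the zeros in \eqref{BHconj} occur on a set of $t$ of density tending to zero, which is defined by those sizes.
\end{rem}

\section{Strategy of the proofs, key ingredients and detailed results}

For an $L$-function $L$, let $Z_L(\tau)=e^{i\theta_L(\tau)}L(1/2+i\tau)$ be its Hardy function, which is real for real $\tau$. In degree $d$ we have $\theta_L'(\tau)=\pi\ell+O(1)$ for $\re(\tau)\asymp T$ and $\im(\tau)\ll1$. The phases $\theta_{L_j}$ differ by constants. We choose the signs so that $\sum_jb_jZ_{L_j}(\tau)$ has the same zeros as $F(1/2+i\tau)$ and, in Theorem \ref{Main}, so that $Z_{L_j}=\prod_{a\in I_j}Z_{M_a}$.

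We begin with Theorem \ref{Upper}. Let $X=T^{\eta_0}$, where $\eta_0>0$ is a small constant. Put $\sigma_1=1/2+2/\log X$ and
$$D_j(t)=\sum_{\substack{n\le X\\ n=p\text{ or }p^2}}\frac{\beta_{L_j}(n)}{n^{\sigma_1+it}}\min\Big(1,\frac{2\log(X/n)}{\log X}\Big),\qquad r(t)=1+\frac1\ell\sum_{j}|D_j'(t)|.$$

\begin{lem}[Selberg]\label{Selberg}
Assume the GRH and let $t,t'\asymp T$. The normalized ordinates of $L_j$ satisfy $\sum_\gamma(1+x_\gamma^2)^{-1}\ll r(t)$, and for real $|x|\le2$,
\begin{equation}\label{localsize}
\log|Z_{L_j}(t+x/\ell)|=\re D_j(t)+\sum_{|x-x_\gamma|\le1}\log|x-x_\gamma|+O(r(t)).
\end{equation}
The number of ordinates in $[t,t')$ is $\pi^{-1}\big[\theta_{L_j}+\im D_j\big]_t^{t'}+O(r(t)+r(t'))$.
\end{lem}

\begin{proof}
The first and last assertions, and the estimates $\log L_j(\sigma_1+it)=D_j(t)+O(r(t))$ and $(L_j'/L_j)(\sigma_1+it)\ll\ell r(t)$, come from Selberg's argument in \cite[\S\S14.20--14.21]{Ti}. That argument uses only the Dirichlet series for $L_j'/L_j$, the Hadamard product and Stirling's formula. Higher prime powers contribute $O(1)$ by \eqref{powers} below. By the Hadamard product, $L_j'/L_j\ll\ell r(t)$ also on the segment from $\sigma_1+it$ to $\sigma_1+i(t+x/\ell)$. Moving horizontally from there to the critical line changes $\log|L_j|$ by
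$$-\frac12\sum_\gamma\log\Big(1+\frac{\ell^2(\sigma_1-1/2)^2}{(x-x_\gamma)^2}\Big)+O(1).$$
This gives \eqref{localsize}.
\end{proof}

The \emph{leader} at $t$ is the index $j$ for which $\re D_j(t)$ is largest, and $\Gamma(t)$ denotes its margin over the second largest. For an integer $H\ge1$ put
$$\Omega_H(t)=\max_{m=0,1,\dots,H}\Big(r(t+m/\ell)+\sum_j|D_j(t+m/\ell)-D_j(t)|\Big).$$

\begin{pro}\label{Concentration}
For $1\le H\le V^2$ and $R\ge1$ we have $\E_T\,\Omega_H^8\ll H^2$ and
$$\E_T\big[(1+H^{-1/4}\Omega_H)^8\,\one_{\Gamma\le R}\big]\ll R/\sqrt V.$$
\end{pro}

As in \cite{BH}, a zero of the leader gives a critical zero of $F$, unless the margin is small or another zero is very close. The danger is that all the small gaps might fall where the margin is small. Proposition \ref{Concentration} shows that the set where this happens is strongly clustered, whereas Hypothesis S says that small gaps are not. A counting argument of Peierls type exploits this difference.

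For Theorem \ref{Main} we follow \cite{LL} in comparing $F$ with a random model. Ours is a variant of the hybrid model of Gonek, Hughes and Keating \cite{GHK}. In the \emph{arithmetic setting}, $t$ is uniform in $[T,2T]$ and
$$f_a(z)=Z_{M_a}(t+z/\ell).$$
To define the \emph{model}, let $A\ge100$ be a constant. Put $\omega=V^A$ and $\sigma=1/2+\omega/\ell$, and let $P$ be the least multiple of $d$ exceeding $\omega^{30}$. We take the following independent objects: uniform signs $\epsilon_a$; variables $\X(p)$ uniform on the unit circle; Haar unitary matrices of sizes $N_a=\delta_aP$, with eigenvalues $e^{2\pi ix_{a,k}/P}$; and centered Gaussian variables $G_a'$ of variance
$$v=v_1+\tfrac12\log(1-e^{-4\pi\omega/P}),\qquad\text{where }v_1=\frac12\int_{e^\omega}^\infty\frac{dx}{x^{2\sigma}\log x}.$$
Note that $v=V/2+O(\log V)$. In the model we put
$$f_a(z)=\epsilon_ae^{E_a+G_a'}\prod_{k\le N_a}2\sin\frac{\pi(z-x_{a,k})}P,\qquad E_a=\re\sum_{p\le e^\omega}\sum_{k\ge1}\frac{\beta_{M_a}(p^k)\X(p)^k}{p^{k\sigma}}.$$
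In both settings we write
$$\F_j=b_j\prod_{a\in I_j}f_a,\qquad\F=\sum_j\F_j,\qquad\mathbf f=\Big(\sgn f_a(0),\ \log|f_a(0)|,\ \frac{f_a'}{f_a}(0)\Big)_{a\le q}.$$
The model is invariant under real translations. In the arithmetic setting, a translation by at most $\ell$ changes probabilities by $O(1/T)$.

\begin{thm}\label{Comparison}
Assume Hypothesis G and let $B\ge1$. If $A$ is large enough, then $\E_T\Psi(\mathbf f)=\E\Psi(\mathbf f)+O(V^{-B})$ for all $\Psi$ with $|\Psi|\le1$ and Lipschitz constant at most $V^B$.
\end{thm}

Let $\mathcal D$ be the expected number of real zeros of $\F$ per unit length in the model.

\begin{thm}\label{Count}
Assume Hypothesis G. If $A$ is large enough, then both $N_F^{\rm off}(T)$ and $N_F^*(T)$ equal $T\ell\,(1-\mathcal D+O(V^{-2}))$.
\end{thm}

\begin{thm}\label{Random}
We have
$$\mathcal D=1-\frac{8\pi}{\sqrt V}\sum_{j=1}^J(1-\gamma_0+h_j)\frac{K_j}{\xi_j}+O\Big(\frac{(\log V)^2}V\Big),$$
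and every $K_j$ is positive.
\end{thm}

Theorem \ref{Main} follows at once from Theorems \ref{Count} and \ref{Random}.

In Section \ref{sec:upper} we deduce Theorem \ref{Upper} from Proposition \ref{Concentration}. Section \ref{sec:prelim} collects preliminary results, and Proposition \ref{Concentration} is proved in Section \ref{sec:conc}. Sections \ref{sec:comp}, \ref{sec:count} and \ref{sec:rand} contain the proofs of Theorems \ref{Comparison}, \ref{Count} and \ref{Random}. Implied constants may depend on $F$, on $A$ and on the constants in the hypotheses. We call a quantity \emph{negligible} if it is $O_B(V^{-B})$ for every $B$.

\section{Proof of Theorem \ref{Upper}}\label{sec:upper}

We split dyadically according to the size of $\Omega_H$, or of $r\le\Omega_1$. Proposition \ref{Concentration} then gives, for $K\ge1$ and $H\le V^2$,
\begin{equation}\label{wall}
\E_T\big[\Omega_H\one_{\Gamma\le K\Omega_H}\big]\ll\frac{K\sqrt H}{\sqrt V},\qquad\E_T\big[r\,\one_{\Gamma\le Kr^2}\big]\ll\frac K{\sqrt V}.
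\end{equation}
Let $H_0$ be the largest power of $2$ not exceeding $V^2$. Starting from a uniformly chosen point of $[T,T+H_0/\ell]$, we cut $[T,2T]$ into cells $[t,t+1/\ell)$ and group these into blocks of $H_0$ cells. The pieces left at the two ends contain $O(\log T)$ zeros. The leader of a cell is the leader at its left endpoint.

\smallskip\noindent\textbf{Step 1: the zeros of the leaders.}
Let $\mathcal N$ be the sum, over all cells, of the number of zeros of the leader in that cell. Decompose each block into the maximal dyadic sub-blocks on which the leader is constant, and apply Lemma \ref{Selberg} to each of these. The increments of $\theta_{L_j}/\pi$ do not depend on $j$, and they add up to $T\ell+O(T)$.

If a maximal sub-block is proper, let its dyadic parent start at $t$ and have $H$ cells. The leader changes on the parent, so $\Gamma(t)\le2\Omega_H(t)$. The remaining terms in Lemma \ref{Selberg} are $O(\Omega_H(t))$. On averaging over the starting point, \eqref{wall} shows that the mean of $|\mathcal N-T\ell|$ is
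\begin{equation}\label{leaders}
\ll T+T\ell\Big(\frac{\E_T\Omega_{H_0}}{H_0}+\sum_{H=2^k\le H_0}\frac1H\E_T\big[\Omega_H\one_{\Gamma\le2\Omega_H}\big]\Big)\ll\frac{T\ell}{\sqrt V}.
\end{equation}

\smallskip\noindent\textbf{Step 2: sign changes.}
Let $\eps(t)$ be the least distance between two normalized ordinates in $[-1,2]$ of one and the same $L_j$, or $1$ if that is smaller. Put $e(t)=\log(3/\eps(t))\in[1,\infty]$. Call $t$, and the cell starting at $t$, \emph{bad} if $\Gamma(t)\le C_1r(t)e(t)$, where $C_1$ is a large constant.

Let $\gamma$ be a zero of the leader $L_j$ in a cell that is not bad. By Lemma \ref{Selberg}, at the two points $x=x_\gamma\pm\eps(t)/3$ we have
$$\log|Z_{L_j}|\ge\re D_j(t)-O(r(t)e(t)),\qquad\log|Z_{L_k}|\le\re D_k(t)+O(r(t)).$$
So $\sum_kb_kZ_{L_k}$ has the sign of $b_jZ_{L_j}$ at both points, and it vanishes between them.

The intervals obtained in this way are disjoint. For two zeros of the same $L_j$, this follows from the definition of $\eps(t)$. Moreover, two adjacent cells that are not bad have the same leader, since \eqref{localsize} gives $\re D_k(t+1/\ell)-\re D_k(t)\ll r(t)+r(t+1/\ell)$.

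A cell contains $O(r(t))$ zeros of its leader. By \eqref{leaders}, $F$ therefore has at least $N_F(T)-O\big(T\ell(V^{-1/2}+\E_T[r\one_{\rm bad}])\big)$ distinct zeros on the line. Hence
\begin{equation}\label{reduction}
N_F^*(T)\ll T\ell\big(V^{-1/2}+\E_T[r\one_{\rm bad}]\big).
\end{equation}

\smallskip\noindent\textbf{Step 3: the bad cells.}
Let $K^*=(2/\alpha)\log V$. The case $k=1$ of Hypothesis S gives $\pr_T(e\ge K^*)\ll V^{-2}$, and so $\E_T[r\one_{e\ge K^*}]\ll1/V$. By \eqref{wall}, the bad $t$ with $e<K^*$ contribute $O(K^*/\sqrt V)$. This proves the second assertion of the theorem.

By \eqref{wall} again, the bad $t$ with $e\le r$, or with $e$ bounded, contribute $O(V^{-1/2})$. The others satisfy $K\le e<2K$ and $r<2K$ for some power of two $K\le K^*$, which we may assume to exceed a large constant. It is therefore enough to show that the set
$$\mathcal A=\{t\in[T,2T]:\ \Gamma(t)\le4C_1K^2,\ e(t)\ge K\}$$
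has probability at most $K^{-2}V^{-1/2}$. Suppose that it does not.

For $t\in\mathcal A$ let $\nu(t)$ be the least integer $m\ge1$ with $t+m/\ell\in\mathcal A$, or $\infty$ if there is none. The $H$ translates of $\{t\in\mathcal A:\nu(t)\ge H\}$ by $-m/\ell$, with $0\le m<H$, are disjoint. On each of them $\Gamma\le4C_1K^2+2\Omega_H\ll K^2\Omega_H$. So \eqref{wall} gives
$$\pr_T(\nu\ge H\mid\mathcal A)\ll K^4H^{-1/2}\qquad(H\le V^2).$$
In particular, the mean of $\log\min(\nu,V)$ on $\mathcal A$ is at most $9\log K$.

Put $c=\alpha/(2J)$ and $k=\lceil2\log V/(cK)\rceil$, and let $\nu_1,\dots,\nu_k$ be the successive return times to $\mathcal A$. Where it is defined, the map $t\mapsto t+\nu(t)/\ell$ is injective and preserves measure. Hence a proportion $O(kK^4V^{-1/2})=o(1)$ of $\mathcal A$ has some $\nu_i>V$. By Markov's inequality, at least a third of $\mathcal A$ satisfies
$$\max_i\nu_i\le V\qquad\text{and}\qquad\nu_1\cdots\nu_k\le K^{18k}.$$
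The number of such $k$-tuples is at most $K^{36k}\zeta(2)^k\le K^{37k}$.

Fix one of them, and put $m_i=\nu_1+\dots+\nu_i\le V^2$. Each interval $[m_i-1,m_i+2]$ contains two ordinates of some $L_j$ at distance at most $3e^{-K}$, and the same $j$ serves for at least $k/J$ of the intervals. By Hypothesis S, this has probability $\ll2^k(e^{-cKk}+V^{-2})\ll2^kV^{-2}$. Since $K$ exceeds a large constant and $K\ll\log V$, we conclude that
$$\pr_T(\mathcal A)\ll(2K^{37})^kV^{-2}\ll V^{-1}.$$
This is a contradiction. Hence $\E_T[r\one_{\rm bad}]\ll V^{-1/2}$, and \eqref{reduction} completes the proof. \qed

\section{Preliminary results}\label{sec:prelim}

Let $\varpi_p=(p^{-1}\sum_{j,i}|\alpha_{j,i}(p)|^2)^{1/2}$. By A1 and A3 there is $c>0$ such that the coefficients $\beta$ of each of our $L$-functions satisfy
\begin{equation}\label{powers}
\sum_{k\ge m}\frac{|\beta(p^k)|}{p^{k/2}}\ll\varpi_p^m\quad(m=1,2,3),\qquad\sum_{p>y}\varpi_p^3\ll y^{-c}.
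\end{equation}
Extend $\X$ multiplicatively to the positive rationals. By \cite[Lemma 4.4]{LL},
\begin{equation}\label{subG}
\E\Big|\sum_{n=p\text{ or }p^2}a(n)\X(n)\Big|^{2k}\le\Big(Ck\sum|a(n)|^2\Big)^k.
\end{equation}
Let $\mathcal P(t)=\sum a(m/n)(m/n)^{-it}$ be a sum over reduced fractions with $mn\le T^{1/3}$, and let $\mathcal P(\X)=\sum a(m/n)\X(m/n)$. The frequencies are $\gg T^{-2/3}$ apart. The mean value theorem of \cite{MV} and direct integration therefore give
\begin{equation}\label{MVT}
\E_T|\mathcal P|^2\ll\E|\mathcal P(\X)|^2,\qquad\E_T\mathcal P=\E\mathcal P(\X)+O\Big(T^{-2/3}\sum|a(m/n)|\Big).
\end{equation}

Let $\mathsf U$ be a Haar unitary matrix of size $N$, and put $p_k=\operatorname{Tr}\mathsf U^k$. By \cite[Theorem 2.1]{DE}, we have $\E p_k\overline{p_m}=\one_{k=m}\min(k,N)$ for $k,m\ge1$. Moreover, $\E\prod p_k^{a_k}\overline{p_k}^{\,b_k}$ is the same as for independent complex Gaussian variables of variance $k$, provided that $\sum ka_k,\sum kb_k\le N$. By \cite{KS},
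\begin{equation}\label{KS}
\E|\det(I-\mathsf U)|^2=N+1,\qquad\E|\det(I-\mathsf U)|^{-1/2}\ll N.
\end{equation}

\begin{lem}\label{Regular}
In both settings, outside an event of negligible probability, we have
\begin{equation}\label{growth}
\log|f_a(z)|\le\pi\delta_a|\im z|+O(V^4)\quad(|z|\le\ell),\qquad\text{with equality if }|\im z|\ge V^4 .
\end{equation}
\end{lem}

\begin{proof}
We start with the arithmetic setting, and write $M=M_a$. By A4 we may assume that $M$ has no zero with $\re(s)>1/2+V^4/(4\ell)$ and $|\im(s)-t|\le3\log T$. Then $\log M(s)\ll(\log T)^2$ for $\re(s)\ge1/2+V^4/(2\ell)$ and $|\im(s)-t|\le2\log T$.

Let $V^4\le y\le\omega$, $s=1/2+y/\ell+it'$ with $|t'-t|\le\log T$, and $X_y=\exp(10V\ell/y)$. In the integral of $\log M(s+w)\Gamma(w)X_y^w$ over $\re(w)=1$, we move the part with $|\im w|\le\log T$ to $\re(w)=-y/(2\ell)$. This gives
\begin{equation}\label{Dpoly}
\log M(s)=\sum_{n\le X_y^2}\frac{\beta_M(n)}{n^s}e^{-n/X_y}+O\Big(\frac1{\log T}\Big).
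\end{equation}

Take $y=V^4$ and $k=\lceil V\rceil$, and call this sum $D(t')$. By \eqref{powers}--\eqref{MVT}, the $2k$-th moments of $D$ and of $D'/\log T$ are $\ll(CkV)^k$. We bound $\sup|D|^{2k}$ by the integral of $|D|^{2k}+2k|D|^{2k-1}|D'|$. It follows that, outside an event of negligible probability, $|D(t')|\le V^2$ for all $|t'-t|\le\log T$.

Now apply the two constants theorem to $\pm\log|M|$ in the rectangle $1/2+V^4/\ell\le\re(s)\le2$, $|\im(s)-t|\le\log T$. It gives $\log|M(s)|\ll V^2$ in the part where $|\im(s)-t|\le2$. This proves \eqref{growth} for $|\im z|\ge V^4$. A second application, to $\log|f_a|$ in the rectangle $|\im z|\le V^4$, $|\re z|\le2\ell$, gives the remaining upper bound.

In the model we may assume that $|E_a+G_a'|\le V^2$. For $\im z\ge0$ and $w=e^{2\pi iz/P}$, the product of sines has modulus $e^{\pi\delta_a\im z}|\det(I-w\mathsf U^*)|$. By \eqref{KS} we may assume that the means of $|\det|^2$ and $|\det|^{-1/2}$ over $|w|=1$ are at most $e^V$. The first bound gives $|\det|^2\ll Pe^V$ for $|w|\le1$. By subharmonicity, the second gives $|\det|^{-1/2}\ll Pe^V$ for $\im z\ge1$.
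\end{proof}

From now on we put $U=\omega^{1/100}$ and $Y=\omega^{13}$.

\begin{lem}\label{Coarse}
For $\mathbf u\in\R^q$ with $|\mathbf u|\le U$,
$$\E_T\exp\Big(i\sum_au_a\log|M_a(\sigma+it)|\Big)=e^{-v_1|\mathbf u|^2/2}\,\E\exp\Big(i\sum_au_aE_a\Big)+O(U^2/\omega).$$
\end{lem}

\begin{proof}
We use \eqref{Dpoly} with $y=\omega$, and expand the exponential to order $2k$, where $k=\lfloor\sqrt\omega\rfloor$. The mean of the remainder is $\ll(CU^2V/k)^k$, both for $n^{-it}$ and for $\X(n)$. The Taylor polynomial has length $T^{o(1)}$, so \eqref{MVT} allows us to replace $n^{-it}$ by $\X(n)$. The resulting sum differs from the complete series $\sum\beta_{M_a}(n)\X(n)n^{-\sigma}$ by $O(1/\log T)$ in $L^2$.

In the characteristic function of the complete series, a prime $p>e^\omega$ contributes the factor
$$\exp\Big(-\frac1{4p^{2\sigma}}\Big|\sum_au_a\beta_{M_a}(p)\Big|^2+O(U^3\varpi_p^3)\Big).$$
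By A5, \eqref{powers} and partial summation, the product of these factors is $\exp(-v_1|\mathbf u|^2/2+O(U^2/\omega))$.
\end{proof}

Fix a smooth radial function $0\le\chi\le1$ on $\mathbb C$, equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$.

\begin{lem}\label{Local}
If \eqref{growth} holds, then for $|z|\le2\omega^6$,
$$\frac{f_a'}{f_a}(z)=\sum_{f_a(\rho)=0}\frac{\chi(\rho/Y)}{z-\rho}+O(\omega^{-7}).$$
\end{lem}

\begin{proof}
Let $u=\log|f_a|-\pi\delta_a|\im z|$. Then $\Delta u/2\pi$ is the counting measure of the zeros minus $\delta_a$ times Lebesgue measure on $\R$. We have $\int_{|w|\le2Y}|u|\ll V^4Y^2$. Indeed, this follows from \eqref{growth} and, near the real axis, from the sub-mean value inequality for $\log|f_a|$ on discs of radius $3V^4$ centered on $\im w=V^4$. By Green's formula,
$$u(z)=\frac1{2\pi}\int\chi(w/Y)\log\frac{|z-w|}Y\,\Delta u(w)-\frac1{2\pi}\int_{Y\le|w|\le2Y}u(w)\,\Delta_w\Big(\chi(w/Y)\log\frac{|z-w|}Y\Big).$$
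The last term has gradient $O(V^4/Y)$ in $z$. The function
$$\pi|\im z|-\int_\R\chi(x/Y)\log\frac{|z-x|}Y\,dx$$
equals $Yh(z/Y)$, where $h$ is a fixed even harmonic function on the unit disc. Its gradient is therefore $O(|z|/Y)$. The lemma follows on differentiating.
\end{proof}

\begin{lem}\label{Smooth}
Let $\mathbf x,\mathbf x'$ be random elements of $\{\pm1\}^q\times\R^n$ whose Fourier transforms differ by at most $\eta$ at all frequencies of size at most $W$. If $|\Psi|\le1$ and $\Psi$ has Lipschitz constant $\Lambda\ge1$, then for $R\ge1$,
$$\E\Psi(\mathbf x)-\E\Psi(\mathbf x')\ll\pr(|\mathbf x'|>R)+\Lambda/W+(RW)^n\eta.$$
\end{lem}

\begin{proof}
Multiply $\Psi$ by a Lipschitz cutoff that equals $1$ on the ball of radius $R$ and vanishes outside the ball of radius $2R$. Then convolve with a probability density that has first absolute moment $O(1/W)$ and Fourier support in the ball of radius $W$. This changes the product by $O(\Lambda/W)$, and the Fourier transform of the result has $L^1$ norm $O((RW)^n)$. The same argument with $\Psi=1$ controls the tail of $\mathbf x$.
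\end{proof}

\begin{lem}\label{Pairs}
Assume Hypothesis G. Let $\tau^{-1}$ and $R$ be fixed positive powers of $V$, or let $R\ge1$ be a constant. In both settings, the probability that two zeros of $\prod_af_a$ have real parts in $[-R,R]$ and within $\tau$ of each other is $O(R\tau)$. The probability of a non-real zero with real part in $[-R,R]$ is negligible.
\end{lem}

\begin{proof}
It suffices to show that a given interval of length $2\tau$ contains two real parts with probability $O(\tau^2)$. This holds in the model, and for independent sine processes, because their two-point correlation functions are bounded.

In the arithmetic setting, let $\phi$ be the trapezoid that equals $1$ on the interval and vanishes at distance $\tau$ from it. Let $S=\sum\phi(x_\gamma)$, summed over all the $M_a$. We apply Hypothesis G to the multiples of $\phi$, and Lemma \ref{Smooth} to $\Psi(S)=\min(1,\max(0,S-1))$. This transfers the bound with negligible error.

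Finally, a non-real zero has the same real part as its conjugate, an observation also used in \cite{GLSS}. Since $\tau$ may be any negative power of $V$, the last assertion follows.
\end{proof}

\section{Bounding the concentration: proof of Proposition \ref{Concentration}}\label{sec:conc}

The quantity $\Omega_H^8$ is $\ll$ a sum of $O(H)$ terms $|Q|^8$, where either $Q=1$ or
$$Q(t)=\sum_{\substack{n\le X\\n=p\text{ or }p^2}}a(n)n^{-it},\qquad a(n)\ll\frac{|\beta_{L_j}(n)|}{\sqrt n}\min\Big(1,\frac{H\log n}{\log T}\Big).$$
By A5 we have $\sum|a(n)|^2\ll\log2H$. The first assertion follows from \eqref{subG} and \eqref{MVT}. For the second, it suffices to prove that
\begin{equation}\label{twisted}
\E_T\big[|Q|^8\one_{|\Delta|\le R}\big]\ll R(\log2H)^4/\sqrt V,\qquad\text{where }\Delta=\re(D_j-D_{j'}),\ j\ne j'.
\end{equation}
We majorize the indicator by squares of short polynomials. This uses truncated exponentials on ranges of primes, in the manner of \cite{Ha,RS,ABR}.

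Let $I=\lceil5\log V\rceil$. For $1\le l\le I$, let $\Delta_l$ be the part of $\Delta$ coming from $X^{e^{-l}}<p\le X^{e^{1-l}}$, and let $\Delta_{I+1}$ be the part coming from the smaller primes. The latter primes contribute $O(V^{-6})$ to $\sum|a(n)|^2$, so we may remove them from $Q$. Put $k_l=k_0l$ for $l\le I$, where $k_0$ is a large integer, and put $k_{I+1}=\lceil V^2\rceil$. With $\exp_k(z)=\sum_{m<k}z^m/m!$, define
$$S_l=\sum_{m\ge l}\Delta_m,\qquad\mathcal P_l(a)=\frac12\int_{-1}^1e^{-iua}\prod_{m\ge l}\exp_{k_m}(iu\Delta_m)\,du.$$
Suppose that $|\Delta_m|\le k_m/10$ for all $m\ge l$. Then each factor is within $e^{-k_m}$ of $e^{iu\Delta_m}$, and so $|\mathcal P_l(a)|\ge1/2$ whenever $|S_l-a|\le1$. By considering the largest $l$, if any, with $|\Delta_l|>k_l/10$, we obtain
\begin{multline*}
\one_{|\Delta|\le R}\ll\Big(\frac{\Delta_{I+1}}{k_{I+1}}\Big)^2+\sum_{\substack{a\in\mathbb Z\\|a|\le R}}|\mathcal P_1(a)|^2\\
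+\sum_{l\le I}\Big(\frac{10\Delta_l}{k_l}\Big)^{2k_l}\big(1+(\Delta-S_{l+1})^2\big)\sum_{a\in\mathbb Z}\frac{|\mathcal P_{l+1}(a)|^2}{1+a^2/R^2}.
\end{multline*}
After multiplication by $|Q|^8$, the right-hand side is a sum of squared moduli of polynomials of length $X^{O(k_0)}$. We choose $\eta_0$ small in terms of $k_0$. Then \eqref{MVT} allows us to replace $p^{-it}$ by $\X(p)$, after which the $\Delta_l$ are independent. The first term contributes $O(V^{-3}(\log2H)^4)$.

For the other terms we first average over the primes in $\Delta_{I+1}$. By A5 and \eqref{powers}, we have $\E e^{iw\Delta_{I+1}}\ll e^{-cw^2V}$ for $|w|\le2$. By \eqref{subG}, $\exp_{k_{I+1}}(iu\Delta_{I+1})$ is within $e^{-V}$ of $e^{iu\Delta_{I+1}}$ in $L^2$. Expanding the square, we see that this partial average of $|\mathcal P_l(a)|^2$ is
$$\ll\frac1{\sqrt V}\int_{-1}^1|B_l(u)|^2du,\qquad B_l(u)=\prod_{l\le m\le I}\exp_{k_m}(iu\Delta_m).$$
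For $m\le I$ we have $\E\Delta_m^{2k}\le(Ck)^k$, with $C$ independent of $k_0$ and $\eta_0$. Hence
$$\|B_l(u)\|_8\le\prod_m(1+e^{-k_m})\ll1,\qquad\|(10\Delta_l/k_l)^{2k_l}\|_4\le e^{-k_l},\qquad\|\Delta-S_{l+1}\|_8^2\ll l.$$
Now \eqref{twisted} follows from H\"older's inequality, on summing over $a$ and $l$. \qed

\section{Comparison with the model: proof of Theorem \ref{Comparison}}\label{sec:comp}

The size of $f_a(0)$ is not determined by the nearby zeros. We shall show, however, that an average of $|f_a(x)|^{iu}$ over a long window is close to a constant multiple of the same average of $|f_a(x+i\omega)|^{iu}$. This statement is unchanged when $f_a$ is multiplied by a constant. It therefore depends only on the nearby zeros, and it can be transferred from random matrices.

We first consider a single matrix of size $N=\delta P$. For $P$-periodic functions we write
$$S(\phi)=\sum_{k\le N}\phi(x_k),\qquad\langle\phi,\psi\rangle=\sum_{k\in\mathbb Z}|k|\widehat\phi(k)\overline{\widehat\psi(k)}.$$
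The $x_k$ form a determinantal process, associated with the projection $\Pi$ whose kernel is $\sin(\pi\delta(x-y))/(P\sin(\pi(x-y)/P))$. Thus $\E\prod_kg(x_k)=\det\mathsf T(g)$, where $\mathsf T(g)=\Pi g\Pi$ acts on the range of $\Pi$. We shall use the inequality
\begin{equation}\label{detlip}
|\det(\mathsf A+\mathsf B)-\det\mathsf A|\le e^{\|\mathsf B\|_1}-1\qquad(\|\mathsf A\|\le1).
\end{equation}
It follows from multilinearity and Hadamard's inequality in a basis of singular vectors of $\mathsf B$, and it extends to Fredholm determinants by approximation.

Let $\kappa_y(x)=\log|2\sin(\pi(x+iy)/P)|$ for $y>0$. Then $\widehat\kappa_y(0)=\pi y/P$, and $\widehat\kappa_y(k)=-e^{-2\pi|k|y/P}/(2|k|)$ for $k\neq0$. For $|x|\le P/2$ and $y,y'\le2\omega$ we have
\begin{equation}\label{kappa}
\kappa_y'\ll\frac1{|x|+y},\qquad\kappa_y''\ll\frac1{(|x|+y)^2},\qquad|\kappa_y-\kappa_{y'}|+|\kappa_y'-\kappa_{y'}'|\ll\frac{\omega^2}{x^2}\ \text{ if }|x|\ge\omega.
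\end{equation}
Let $|u|,|\lambda|\le U$, $\omega^5\le|s_1-s_2|\le\omega^6$ and $e_1,e_2\in\{0,1\}$. Put
$$\psi_0=u(\kappa_{1/\omega}-\kappa_\omega)-\lambda(\kappa_{1/\omega}-\kappa_\omega)',$$
$$\psi=e_1\psi_0(\cdot-s_1)-e_2\psi_0(\cdot-s_2),\qquad\phi=u\kappa_\omega(\cdot-s_1)-u\kappa_\omega(\cdot-s_2).$$

\begin{lem}\label{TwoPoint}
There is a number $\mu$ with $|\mu|\le1$, independent of $s_1,s_2,e_1,e_2$, such that
$$\E e^{iS(\psi+\phi)}=\mu^{e_1}\bar\mu^{e_2}e^{-\langle\phi,\phi\rangle/2}+O(\omega^{-1/3}).$$
Moreover, $\E e^{iuS(\kappa_\omega)}=e^{i\pi\delta\omega u}(1-e^{-4\pi\omega/P})^{u^2/4}+O(\omega^{-1/3})$.
\end{lem}

\begin{proof}
We integrate by parts in Weyl's formula, following a method of Johansson \cite{Jo}. Let $\theta_j=2\pi x_j/P$, and for a periodic function $b$ let $\partial_b=\sum_jb(x_j)\,\partial/\partial\theta_j$. For smooth $\Phi$,
$$\E\,\partial_b\Phi=-\E\Big[\Phi\Big(\sum_j\frac{db}{d\theta}(x_j)+\sum_{j\ne l}b(x_j)\cot\frac{\theta_j-\theta_l}2\Big)\Big].$$
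For $b=e^{ik\theta}$ with $k\ge1$, symmetrizing in $j$ and $l$ shows that the inner bracket equals $i(Np_k+\tilde p_k)$, where $\tilde p_k=\sum_{0<m<k}p_mp_{k-m}$.

The $\tilde p_k$ are orthogonal, by rotation invariance. We have $\E|\tilde p_k|^2\le k^3$ for $k\le N$, and always $|\tilde p_k|\le kN^2$. Hence $\|\sum_{k\ge1}\widehat\phi(k)\tilde p_k\|_2\ll NU/\omega$. Since $\widehat\phi(0)=0$, it follows that for $|\Phi|\le1$,
\begin{equation}\label{loop}
\E[S(\phi)\Phi]=\frac1N\E\,\partial_b\Phi+O(U/\omega),\qquad\text{where }\widehat b(k)=i\sgn(k)\widehat\phi(k)\text{ for }k\ne0.
\end{equation}
The constant term of $b$ is at our disposal, because $\E\,\partial_1\Phi=0$.

The conjugate function of $\kappa_\omega$ is odd and bounded, and its derivative is $O(1/\omega)$. Therefore $b(s_1)=b(s_2)$, and we make both values zero. Then $b(x)\ll U\min(1,|x-s_i|/\omega)$ for $i=1,2$. By \eqref{kappa}, for $0\le y\le1$,
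$$\int_0^P|b\,(\psi+y\phi)'|^2dx\ll U^4/\omega.$$
Now $N^{-1}\partial_bS(\psi+y\phi)=(2\pi\delta)^{-1}S(b(\psi+y\phi)')$ has mean $\langle\phi,\psi+y\phi\rangle$. Its variance is $O(U^4/\omega)$, since $\E|p_k|^2\le N$. We apply \eqref{loop} to $\Phi_y=e^{iS(\psi+y\phi)}$ and get
\begin{equation}\label{ode}
\frac d{dy}\E\Phi_y=-\big(\langle\phi,\psi\rangle+y\langle\phi,\phi\rangle\big)\E\Phi_y+O(U^2\omega^{-1/2}).
\end{equation}

We have $\langle\kappa_y(\cdot-x),\kappa_{y'}\rangle=-\frac12\kappa_{y+y'}(x)+\pi(y+y')/(2P)$. So \eqref{kappa} gives
$$\langle\phi,\psi\rangle=(e_1+e_2)c_0+O(U^2/\omega),\qquad c_0=u^2\langle\kappa_\omega,\kappa_{1/\omega}-\kappa_\omega\rangle\ge0.$$
Since $c_0\ge0$, integrating \eqref{ode} does not amplify the error term. We obtain
$$\E\Phi_1=e^{-(e_1+e_2)c_0-\langle\phi,\phi\rangle/2}\,\E e^{iS(\psi)}+O(\omega^{-1/3}).$$

Put $\mu=e^{-c_0}\E e^{iS(\psi_0)}$. It remains to factor $\E e^{iS(\psi)}$ when $e_1=e_2=1$. By \eqref{kappa}, cutting off $\psi_0$ outside $|x|\le\omega^3$ costs $O(U/\omega)$. After this, $e^{i\psi}=(1+g_1)(1+g_2)$, where $|g_i|\le2$ and the supports $A_i$ of $g_i$ have length $2\omega^3$ and distance $\gg\omega^5$. Then
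$$\mathsf T(1+g_1)\mathsf T(1+g_2)-\mathsf T(e^{i\psi})=\Pi g_1\Pi g_2\Pi.$$
Its trace norm is at most $\|\Pi g_1\|_2\|\one_{A_1}\Pi g_2\|_2\ll\omega^{3/2}\omega^{-2}$, and \eqref{detlip} gives the factorization.

The last assertion follows from \eqref{ode} in the same way, with $\psi=0$ and $\phi=u(\kappa_\omega-\pi\omega/P)$.
\end{proof}

\begin{lem}\label{Sign}
Let $e_1=e_2=1$. Let $g=-e^{i(\psi+\phi)}$ between $s_1$ and $s_2$, and $g=e^{i(\psi+\phi)}$ elsewhere. Then $\E\prod_kg(x_k)\ll\omega^{-c}$ for an absolute constant $c>0$.
\end{lem}

\begin{proof}
Since $|g|=1$, we have $\mathsf T(g)^*\mathsf T(g)=I-\Pi\bar g(I-\Pi)g\Pi$. Hence
$$|\det\mathsf T(g)|^2\le\exp\big(-\|(I-\Pi)g\Pi\|_2^2\big)=\exp\Big(-\frac12\iint|g(x)-g(y)|^2|\Pi(x,y)|^2dx\,dy\Big).$$
We keep only $x=s_1-a$ and $y=s_1+b$, with $\omega^2\le a+b\le\omega^3$ and $1/2\le a/b\le2$. In this range, $\psi+\phi$ equals $u\log|\cdot-s_1|$ plus a constant, up to $O(U/\omega)$. So $|g(x)-g(y)|=|1+(a/b)^{iu}|+O(U/\omega)$.

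The integral $\int_{1/2}^2|1+w^{iu}|^2dw$ is positive and continuous in $u$, and it tends to $3$ as $|u|\to\infty$. It is therefore bounded below. Using $a+b$ and $a/b$ as coordinates, we see that the double integral is $\gg\log\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Comparison}]
Let $|\mathbf u|,|\boldsymbol\lambda|\le U$. In both settings put
$$\Theta^*(x)=\prod_a|f_a(x+i\omega)|^{iu_a},$$
$$\Theta(x)=\prod_a|f_a(x+i/\omega)|^{iu_a}\exp\Big(i\lambda_a\re\Big[\frac{f_a'}{f_a}(x+i/\omega)-\frac{f_a'}{f_a}(x+i\omega)\Big]\Big).$$
Let $\mu_*=\prod_a\mu_a$, with $\mu_a$ as in Lemma \ref{TwoPoint}. Let $\varsigma(x)$ be a non-empty product of distinct signs $\sgn f_a(x)$. We claim that in both settings, with an absolute $c>0$,
\begin{equation}\label{key}
\E\Big|\frac1{\omega^6}\int_0^{\omega^6}(\Theta-\mu_*\Theta^*)\,dx\Big|^2+\E\Big|\frac1{\omega^6}\int_0^{\omega^6}\varsigma\,\Theta\,dx\Big|^2\ll\omega^{-c}.
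\end{equation}

Expand the squares as integrals over $(s_1,s_2)$. The range $|s_1-s_2|<\omega^5$ contributes $O(1/\omega)$. In the model, the factors $\epsilon_ae^{E_a+G_a'}$ cancel, and each expectation is a product over $a$. By Lemma \ref{TwoPoint}, the four terms from the first square all equal $|\mu_*|^2\prod_ae^{-\langle\phi_a,\phi_a\rangle/2}+O(\omega^{-1/3})$, and they carry the signs $+,-,-,+$. Lemma \ref{Sign} bounds the second square. This proves \eqref{key} in the model.

Next, we integrate the formula of Lemma \ref{Local} along horizontal segments, and use Lemmas \ref{Regular} and \ref{Pairs}. We also smooth the jumps of $\pi\one_{[s_1,s_2]}$ over intervals of length $1/\omega$, which contain a zero with probability $O(1/\omega)$. Each of the expectations above then takes the form
$$\E\exp\Big(i\sum_a\sum_{f_a(\rho)=0}\tilde\phi_a(\re\rho)\Big)+O(U/\omega).$$
The $\tilde\phi_a$ are the same in both settings. They are supported in $[-2Y,2Y]$ and have Lipschitz constant $O(U\omega^2)$. In the arithmetic setting, Hypothesis G evaluates this expression as a product of sine kernel determinants.

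The model gives the same product, up to $O(Y^2/P)$. Indeed, $\mathsf K_\delta$ is the Gram kernel of the vectors $\mathsf e_x(\xi)=e^{2\pi ix\xi}$ in $L^2[-\delta/2,\delta/2]$. The kernel of $\Pi$ is obtained by rounding $\xi$ to the midpoints of $N$ intervals of length $1/P$, which moves $\mathsf e_x$ by $O(|x|/P)$. The contraction $I+\int(e^{i\tilde\phi_a(x)}-1)\,\mathsf e_x\otimes\mathsf e_x^*\,dx$ therefore changes by $O(Y^2/P)$ in trace norm, and \eqref{detlip} applies. This proves \eqref{key} in the arithmetic setting.

By translation invariance and \eqref{key}, in both settings
$$\E\Theta(0)=\mu_*\E\Theta^*(0)+O(\omega^{-c/2}),\qquad\E\,\varsigma(0)\Theta(0)\ll\omega^{-c/2}.$$
In the arithmetic setting, $\log|f_a(i\omega)|=\log|M_a(\sigma+it)|+\pi\delta_a\omega+O(\omega/\ell)$. By Lemmas \ref{Coarse} and \ref{TwoPoint} and the definition of $v$, the two values of $\E\Theta^*(0)$ thus differ by $O(\omega^{-1/3})$.

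It remains to pass from $\Theta(0)$ to $\mathbf f$. By \eqref{growth} and the gradient estimate for harmonic functions, $\re(f_a'/f_a)(i\omega)\ll V^4/\omega$. There is no zero in $[-\omega^{-1/2},\omega^{-1/2}]$, except with probability $O(\omega^{-1/2})$. By Lemma \ref{Local}, moving from $i/\omega$ to $0$ then changes $\log|f_a|$ and $\re(f_a'/f_a)$ by
$$\ll\omega^{-7}+\omega^{-2}\sum_{\omega^{-1/2}\le|\rho|\le2Y}(|\rho|^{-2}+|\rho|^{-3}).$$
This has mean $O(1/\omega)$, because the zeros have bounded intensity.

Hence the two Fourier transforms of $\mathbf f$ differ by $O(\omega^{-c'})$ at all frequencies up to $U$, where $c'>0$ is absolute. In the model, $\pr(|\mathbf f|>R)\ll V/R$, by \eqref{KS} and the Cauchy law for $f_a'/f_a$ (see the proof of Lemma \ref{Poly}). We conclude by Lemma \ref{Smooth}, with $R=V^{B+1}$, $W=V^{2B}$ and $A$ large.
\end{proof}

\section{Counting the real zeros: proof of Theorem \ref{Count}}\label{sec:count}

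We fix $A$ so that Theorem \ref{Comparison} holds with $B=400$, and put
$$n=V^5,\qquad\tau_1=V^{-15},\qquad\tau_2=V^{-25},\qquad\tau=V^{-70},\qquad\eta=\tau^2.$$
Let $w(x)=\max(0,1-|x|)$. Let $\mathcal Z$ be the sum of $w$ over the real zeros of $\F$, with multiplicity, and let $\mathcal Z_1$ be the sum over the simple ones. Then
$$N_F^{\rm off}(T)=T\ell(1-\E_T\mathcal Z)+O(T),\qquad N_F^*(T)=T\ell(1-\E_T\mathcal Z_1)+O(T),$$
while $\E\mathcal Z=\mathcal D$ in the model.

Put $\mathcal M(x)=\sum_j(|\F_j(x)|+|\F_j'(x)|)$. The ratios $\F(0)/\mathcal M(0)$ and $\F'(0)/\mathcal M(0)$ are Lipschitz functions of $\mathbf f$, with constant $O(1)$. In the model, for $0<\eps<1/2$,
\begin{equation}\label{ball}
\pr\big(|\F(0)|\le\eps\mathcal M(0)\big)\ll\eps\log(1/\eps).
\end{equation}
Indeed, this event implies that $|\F(0)|\le\eps'|\F_j(0)|$ for some $j$, where $\eps'=J\eps(1+\max_k|\F_k'/\F_k(0)|)$. If $\eps'<1/2$, this confines the Gaussian variable $\sum_{a\in I_j}G_a'$ to an interval of length $O(\eps')$ determined by the other variables. Since $\F_k'/\F_k(0)$ has a Cauchy law by Lemma \ref{Poly}, we obtain \eqref{ball}. By Theorem \ref{Comparison}, \eqref{ball} also holds in the arithmetic setting for $\eps\ge V^{-200}$.

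Call an outcome \emph{regular} if \eqref{growth} holds and $|\F(0)|$ and all the $|\F_j(0)|$ exceed $e^{-V^4}$. By \eqref{KS} and \eqref{ball}, the irregular outcomes have negligible probability in the model. By Theorem \ref{Comparison}, they have probability $O(V^{-199})$ in the arithmetic setting. For a regular outcome, each $h\in\{\F,\F_1,\dots,\F_J\}$ has at most $n$ zeros in $|z|\le6$, by Jensen's formula. Landau's lemma \cite[\S3.9]{Ti} gives
\begin{equation}\label{landau}
\frac{h'}h(z)=\sum_{h(\rho)=0,\ |\rho|\le6}\frac1{z-\rho}+O(n)\qquad(|z|\le3).
\end{equation}

\smallskip\noindent\textbf{Step 1: irregular outcomes contribute $O(V^{-2})$ to $\E\mathcal Z$.}
In the model this is clear, since $\mathcal Z\le P$. In the arithmetic setting, Jensen's formula and \eqref{growth} show that for regular $t$ and $1\le R\le\ell/2$, the function $\F$ has $O(V^4R)$ zeros in $|z|\le R$.

Cut $[T,2T]$ into cells of length $1/\ell$, and call a cell \emph{empty} if it contains no regular point. On the other cells $\mathcal Z\ll V^4$, which is enough. A maximal run of $k$ empty cells has $O(V^4k)$ critical zeros within distance $1/\ell$. For $k\le\ell/10$, this follows by using a regular point in an adjacent cell. For larger $k$, it follows from the bound $O(\log T)$ per unit interval. There are $O(V^{-199}T\ell)$ empty cells, so the claim follows.

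\smallskip\noindent\textbf{Step 2: close zeros of $\F$ are rare.}
Let $\mathcal C$ be the event that the outcome is regular and that two zeros of $\F$, counted with multiplicity, lie within $3\tau$ of one point of $[-2,2]$. We show that $\pr(\mathcal C)\ll V^{-15}$. By Lemma \ref{Pairs}, we may assume that the zeros of each $\F_j$ in $|z|\le6$ are $\tau_1$ apart. We then have
\begin{equation}\label{disc}
\F_j(z)\ll\mathcal M(x)\qquad(x\in[-2,2],\ |z-x|\le\tau_2).
\end{equation}
To see this, suppose first that $\F_j$ has no zero within $\tau_1/3$ of $x$. Then $\F_j'/\F_j\ll n/\tau_1$ on the disc by \eqref{landau}, and \eqref{disc} follows. Otherwise $\F_j(z)=(z-\rho)h(z)$, with $h'/h\ll n/\tau_1$ on the disc. In this case $\F_j(z)\ll|\F_j(x)|+\tau_2|h(x)|$, and we use $h=\F_j'-\F_jh'/h$.

On $\mathcal C$, Schwarz's lemma and \eqref{disc} give $\F(x)\ll(\tau/\tau_2)^2\mathcal M(x)$ on a subinterval of $[-2,2]$ of length $\tau$. By \eqref{ball} and translation invariance, this has probability $\ll\tau\tau_2^{-2}\log V\ll V^{-15}$.

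\smallskip\noindent\textbf{Step 3: a smoothed count.}
Let $\vartheta(y)=\min(1,\max(0,y-1))$, so that $\int_\R\vartheta(\eta/|x|)\,dx=2\eta\log2$. Define
$$\mathcal I=\frac1{2\eta\log2}\int_\R w(x)\,\vartheta\Big(\eta\Big|\frac{\F'}{\F}(x)\Big|\Big)dx.$$
We always have $\mathcal I\ll1/\eta$. For a regular outcome, \eqref{landau} shows that the integrand vanishes unless $x$ is within $2n\eta$ of a zero $\rho$ of $\F$. So in this case $\mathcal I\ll n^2$.

If moreover $\mathcal C$ fails, then $\rho$ is the only zero within $3\tau$ of $x$. It is therefore simple and real, and $\F'/\F(x)=1/(x-\rho)+O(n/\tau)$. Thus $\mathcal Z=\mathcal Z_1=\mathcal I+O(n^2\tau)$. Together with Steps 1 and 2, this shows that in both settings $\E\mathcal Z$ and $\E\mathcal Z_1$ equal
$$\frac1{2\eta\log2}\,\E\,\vartheta\Big(\eta\frac{|\F'(0)|}{|\F(0)|}\Big)+O(V^{-2}).$$
By \eqref{ball}, we may replace $|\F(0)|$ here by $\max(|\F(0)|,V^{-150}\mathcal M(0))$. The function under the expectation then has Lipschitz constant $O(V^{300})$ in $\mathbf f$. Theorem \ref{Comparison} completes the proof. \qed

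\section{Analysis of the random model: proof of Theorem \ref{Random}}\label{sec:rand}

Write $\F_j=\pm e^{c_j+G_j}\mathcal T_j$, where $\mathcal T_j$ is the product of the $P$ sine factors, and
$$c_j=\log|b_j|+\sum_{a\in I_j}E_a,\qquad G_j=\sum_{a\in I_j}G_a'.$$
Put $W_j=\log|\mathcal T_j|$, $g_j=W_j'(0)$, $m_j=c_j+W_j(0)$ and $M=1+\max_j(|m_j|+|c_j|)$. We have $\E m_j=\E c_j=\log|b_j|$. By \eqref{subG} and \eqref{KS}, $\|M\|_k\ll_k\log V$ for every $k$.

\begin{lem}\label{Poly}
The variable $g_j$ has the Cauchy law with scale $\pi$. If $x^*$ runs over the $P$ critical points of $\mathcal T_j$ in a period, then
$$\frac1P\E\sum_{x^*}W_j(x^*)=\log2+\gamma_0-1-h_j+O(1/P),\qquad\frac1P\E\sum_{x^*}W_j(x^*)^2\ll(\log V)^2.$$
\end{lem}

\begin{proof}
The first assertion is classical; see \cite{AW}. The function $g=\mathcal T_j'/\mathcal T_j$ is periodic, has negative imaginary part in the upper half-plane, and tends to $-i\pi$ at $i\infty$. So for $y>0$ the mean of $e^{-iyg}$ over a real period is $e^{-\pi y}$, and the assertion follows from translation invariance.

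The derivative $\mathcal T_j'$ has one zero between each two consecutive zeros $x_i$ of $\mathcal T_j$. Comparing growth at $i\infty$ gives $\mathcal T_j'(x)=\pm\pi\prod_{x^*}2\sin(\pi(x-x^*)/P)$. Hence $\prod_i|\mathcal T_j'(x_i)|=\pi^P\prod_{x^*}|\mathcal T_j(x^*)|$. With $z_i=e^{2\pi ix_i/P}$, this says that
$$\sum_{x^*}W_j(x^*)=P\log(2/P)+\sum_{i\ne k}\log|z_i-z_k|.$$
Pairs from different matrices contribute zero on average. Pairs from a single matrix of size $N$ contribute
$$\sum_{m\ge1}\frac{N-\E|p_m|^2}m=\sum_{m\le N}\frac{N-m}m=N(\log N+\gamma_0-1)+O(1).$$
Summing over $N=\delta_aP$ with $a\in I_j$ gives the mean value.

For the mean square, \eqref{KS} gives $\E\max|\mathcal T_j|^2\ll P^{q+1}$, which controls the positive values. Next consider a gap between zeros on which $W_j<-y$. Either it is shorter than $e^{-y/4}$, or it contributes at least $e^{-y/4}$ to the measure of $\{W_j<-y\}$. By the bound on the two-point function and \eqref{KS}, the expected number of such gaps per unit length is $O(P^qe^{-y/4})$. It is also at most $1$, and the result follows.
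\end{proof}

Let $\varphi_j$ and $\Phi_j$ be the density and the distribution function of $G_j$, so that $\varphi_j\ll V^{-1/2}$ and $\varphi_j'\ll V^{-1}$. Define
$$w_{jk}=w_{kj}=\int_\R\varphi_j\varphi_k\prod_{l\ne j,k}\Phi_l,\qquad w_j=\sum_{k\ne j}w_{jk}>0.$$
Integrating by parts and rescaling, we find that
\begin{equation}\label{wj}
w_j=\frac1{\xi_jv}\E\big(G_j\one_{G_j=\max_kG_k}\big)=\frac{8\pi K_j}{\xi_j\sqrt{2v}}=\frac{8\pi K_j}{\xi_j\sqrt V}+O(1/V).
\end{equation}
In particular $K_j>0$.

Given the matrices and the $c_j$, the numbers $y_j=\F_j(0)$ are independent, with densities $\varphi_j(\log|y_j|-m_j)/(2|y_j|)$. Let $d\mathfrak m$ be the product of these densities times $dy_2\cdots dy_J$, on the hyperplane $\sum_jy_j=0$. This measure does not depend on which coordinate is eliminated. The Kac--Rice formula reads
$$\mathcal D=\E\int\Big|\sum_jy_jg_j\Big|\,d\mathfrak m.$$
To verify it, condition on everything except $G_1$ and the sign of $\F_1$. Then apply the area formula to the equation $\log|\F(x)-\F_1(x)|-c_1-W_1(x)=G_1$, and use translation invariance. We write
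\begin{equation}\label{split}
\mathcal D=\sum_j\mathcal D_j-\E\int\mathcal R\,d\mathfrak m,\qquad\mathcal D_j=\E\int|y_jg_j|\,d\mathfrak m,\qquad\mathcal R=\sum_j|y_jg_j|-\Big|\sum_jy_jg_j\Big|.
\end{equation}

\subsection{The terms $\mathcal D_j$}
Let $B_j=\log|\sum_{k\ne j}\F_k(0)|-c_j$, which is independent of $\mathcal T_j$, and put $Q_j(y)=\E\Phi_j(y-B_j)$. Then $\mathcal D_j=\frac12\E\big[|g_j|Q_j'(W_j(0))\big]$. This is half the expected total variation of $Q_j(W_j(x))$ per unit length. On each gap between zeros, that function rises from $0$ to $Q_j(W_j(x^*))$ and returns to $0$. By Taylor's formula and Lemma \ref{Poly},
\begin{equation}\label{Dj}
\mathcal D_j=\frac1P\E\sum_{x^*}Q_j(W_j(x^*))=Q_j(0)+(\log2+\gamma_0-1-h_j)Q_j'(0)+O\Big(\frac{(\log V)^2}V\Big).
\end{equation}

Let $k^*$ be the index $k\ne j$ for which $G_k$ is largest. Then
$$B_j=G_{k^*}+(m_{k^*}-c_j)+R'+R'',$$
where
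$$R'=\max_{k\ne j}\log|y_k|-\log|y_{k^*}|,\qquad R''=\log\frac{|\sum_{k\ne j}y_k|}{\max_{k\ne j}|y_k|}.$$
We have $0\le R'\le2M$, and $R'=0$ unless two of the $G_k$ are within $2M$ of each other. Hence $\E R'\ll(\log V)^2/\sqrt V$.

If $|R''|>x$ with $0<x\le1$, then two of the $\log|y_k|$ are within $O(\log(2/x))$ of each other. If $|R''|>x$ with $x>1+\log J$, then some $G_k$ lies in an interval of length $O(e^{-x})$ determined by the other variables. Hence $\E(|R''|+R''^2)\ll V^{-1/2}$.

We now expand about $G_{k^*}$, and note that $\E[\varphi_j(G_{k^*})\one_{k^*=k}]=w_{jk}$. This gives $Q_j'(0)=w_j+O(\log V/V)$ and
$$Q_j(0)=\pr\big(G_j=\max_kG_k\big)+\sum_{k\ne j}w_{jk}\log\Big|\frac{b_j}{b_k}\Big|+O\Big(\frac{(\log V)^2}V\Big).$$
When we sum over $j$, the first terms add up to $1$, and the second terms cancel by symmetry. So \eqref{Dj} gives
\begin{equation}\label{sumDj}
\sum_j\mathcal D_j=1+\sum_j(\log2+\gamma_0-1-h_j)w_j+O\Big(\frac{(\log V)^2}V\Big).
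\end{equation}

\subsection{The remaining term}
Let $g^{(1)}\ge g^{(2)}$ be the two largest of the $|g_j|$. Then $0\le\mathcal R\ll g^{(2)}\max_j|y_j|$. Since the $g_j$ are independent Cauchy variables, $\|g^{(2)}\|_{3/2}\ll1$.

For $j<k$, let $\Sigma_{jk}$ be the part of the hyperplane on which $|y_j|$ and $|y_k|$ are the two largest coordinates. Eliminating $y_j$, we have
$$\int_{\Sigma_{jk}}\mathcal R\,d\mathfrak m=\frac12\E'\Big[\one_{\Sigma_{jk}}\frac{\mathcal R}{|y_j|}\varphi_j(\log|y_j|-m_j)\Big],$$
where $\E'$ is the conditional expectation over the $y_l$ with $l\ne j$. Put $\varrho=\max_{l\ne j,k}|y_l/y_k|$, with $\varrho=0$ if $J=2$. On $\Sigma_{jk}$ we have $\varrho\le1$, $|y_j|\asymp|y_k|$ and $y_j=-y_k(1+O(\varrho))$. Therefore
$$\frac{\mathcal R}{|y_j|}=|g_j|+|g_k|-|g_j-g_k|+O\big(\min(g^{(2)},\varrho g^{(1)})\big),$$
$$\varphi_j(\log|y_j|-m_j)=\varphi_j(G_k)+O(M/V).$$
Moreover, $\one_{\Sigma_{jk}}=\one_{k^*=k}$ outside an event of conditional probability $O(M/\sqrt V)$. For $J\ge3$, the variable $\log\varrho$ has density $O(V^{-1/2})$. It follows that
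$$\int_{\Sigma_{jk}}\mathcal R\,d\mathfrak m=\frac{w_{jk}}2\big(|g_j|+|g_k|-|g_j-g_k|\big)+O\Big(\frac{(1+g^{(2)})(M+\log(2+g^{(1)}))}V\Big).$$
By H\"older's inequality, the error term has mean $O(\log V/V)$.

The bracket in the main term equals $2\min(|g_j|,|g_k|)$ if $g_j$ and $g_k$ have the same sign, and it vanishes otherwise. Its mean is therefore
$$\int_0^\infty\Big(\frac2\pi\arctan\frac\pi x\Big)^2dx=4\log2.$$
Summing over $j<k$, we get $\E\int\mathcal R\,d\mathfrak m=\log2\sum_jw_j+O(\log V/V)$. Theorem \ref{Random} now follows from \eqref{split}, \eqref{sumDj} and \eqref{wj}. \qed

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and S. Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields 163 (2015), 61--87.

\bibitem{ABR} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, \emph{The Fyodorov--Hiary--Keating conjecture. I}, arXiv:2007.00988.

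\bibitem{BHNN} Y. Barhoumi, C. P. Hughes, J. Najnudel and A. Nikeghbali, \emph{On the number of zeros of linear combinations of independent characteristic polynomials of random unitary matrices}, arXiv:1301.5144.

\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. 80 (1995), 821--862.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the zeros of certain Dirichlet series I, II}, J. London Math. Soc. 11 (1936), 181--185 and 307--312.

\bibitem{DE} P. Diaconis and S. N. Evans, \emph{Linear functionals of eigenvalues of random matrices}, Trans. Amer. Math. Soc. 353 (2001), 2615--2633.

\bibitem{Do} J. Dousselin, \emph{Zeros of linear combinations of Dirichlet $L$-functions on the critical line}, arXiv:2311.10285.

\bibitem{GLSS} D. A. Goldston, J. Lee, J. Schettler and A. I. Suriajaya, \emph{Pair correlation conjecture for the zeros of the Riemann zeta-function I: simple and critical zeros}, preprint, 2025.

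\bibitem{GHK} S. M. Gonek, C. P. Hughes and J. P. Keating, \emph{A hybrid Euler--Hadamard product for the Riemann zeta function}, Duke Math. J. 136 (2007), 507--549.

\bibitem{Ha} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{He1} D. A. Hejhal, \emph{On a result of Selberg concerning zeros of linear combinations of $L$-functions}, Int. Math. Res. Not. (2000), no. 11, 551--577.

\bibitem{He2} D. A. Hejhal, \emph{On the horizontal distribution of zeros of linear combinations of Euler products}, C. R. Math. Acad. Sci. Paris 338 (2004), 755--758.

\bibitem{Jo} K. Johansson, \emph{On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations}, Bull. Sci. Math. 112 (1988), 257--304.

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. 214 (2000), 57--89.

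\bibitem{La} Y. Lamzouri, \emph{Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions}, arXiv:2610.26841.

\bibitem{LL} Y. Lamzouri and Y. Lee, \emph{The number of zeros of linear combinations of $L$-functions near the critical line}, arXiv:2010.10490.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974), 73--82.

\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. 202 (2015), 1029--1068.

\bibitem{Re} I. Rezvyakova, \emph{On the zeros of linear combinations of $L$-functions of degree two on the critical line. Selberg's approach}, arXiv:2501.00551.

\bibitem{Se} A. Selberg, \emph{Zeros on the critical line of linear combinations of $L$-functions}, lecture notes, 1998.

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, second edition, revised by D. R. Heath-Brown, Oxford University Press, 1986.

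\end{thebibliography}

\end{document}
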